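\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\e{\varepsilon}
\newcommand\ld{\lambda}
\newcommand\ph{\varphi}
\newcommand\SL{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}

\title{Isospectral metrics on the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth Riemannian metrics on the two-dimensional torus
that are isospectral and not isometric. They occur in arbitrarily large
finite families, in every conformal class and arbitrarily close to the
flat metric. They remain isospectral after twisting by any character,
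and their universal covers are not isometric. With bounded measurable
conformal factors we obtain uncountable families.
\end{abstract}
\maketitle

\section{Introduction}
Two closed Riemannian manifolds are \emph{isospectral} if their Laplace
operators have the same eigenvalues with the same multiplicities. Since
Milnor's example \cite{Mi} one knows that such manifolds need not be
isometric, and one asks on which manifolds this can happen.

For surfaces the first examples are due to Vign\'eras \cite{Vi}. The
covering method of Sunada \cite{Su} made it possible to lower the genus.
See the paper \cite{Bu} of Buser for genus $5$ and genus at least $7$,
the paper \cite{BT} of Brooks and Tse for genus $3$, $4$ and $6$, and the
paper \cite{BK} of Barden and Kang for genus $2$. The examples of genus
$2$ and $3$ have variable curvature. Brooks, Gornet and Gustafson
\cite{BGG} obtain large families of mutually isospectral surfaces by
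letting the genus grow. In all these examples the surfaces have a common
Riemannian cover. In higher dimensions there are other methods; see
Gordon \cite{Go}.

As far as I know, the question has remained open for smooth surfaces of
genus $0$ and $1$. (With conical singularities there are examples, such
as the doubles of the plane domains in \cite{BCDS}.) The known results
for the torus point to rigidity. A flat two-dimensional torus is
determined by its spectrum among all smooth closed surfaces; see
\cite{BGM}. Henheik, Kaloshin, Li and Vig \cite{HKLV} show that a generic
Liouville metric has no non-trivial isospectral conformal deformation
that is linear in the parameter. Rigidity theorems for potentials and
connections on flat tori are given by Eskin, Ralston and Trubowitz
\cite{ERT} and by Guillemin \cite{Gu}.
\smallskip

In this paper I settle the case of genus $1$.

\begin{thm}\label{thmA}
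There are two $C^\infty$ Riemannian metrics on the two-dimensional torus
that are isospectral and not isometric.
\end{thm}

The metrics are explicit. One starts with a flat torus carrying three
parallel ridges, which have the same asymmetric cross section and are
unequally spaced. The second metric arises by interchanging two of the
spacings.\smallskip

On a torus $\RR^2/\Lambda$ the Laplace operator is one member of a
family, with the characters $\chi$ of $\Lambda$ as the parameter. The
spectra for all unitary $\chi$ together form the \emph{Floquet spectrum}.
This is much more information than a single spectrum. It still does not
determine the metric, not even up to a bounded number of possibilities,
and not even near a flat metric.

\begin{thm}\label{thmB}
Let $g_0$ be a flat metric on the two-dimensional torus $T$, let
$\mathcal U$ be a neighborhood of the constant function $1$ in
$C^\infty(T)$, and let $N\geq 2$. There are positive functions
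$\rho_1,\dots,\rho_N\in\mathcal U$ such that the metrics $\rho_j\,g_0$ have
the following properties.
\begin{enumerate}
\item[(i)] For each unitary character of $\pi_1(T)$ they have the same
twisted spectrum, for the Laplace operator on functions, for the Laplace
operator on forms, and for the Dirac operator.
\item[(ii)] Their universal Riemannian covers are pairwise non-isometric.
\end{enumerate}
\end{thm}

Theorem~\ref{thmA} is a special case. By (ii) these metrics cannot be
obtained with Sunada's method. I know no earlier isospectral closed
surfaces without a common Riemannian cover, and no earlier smooth
isospectral families of unbounded size on a fixed closed surface.
\smallskip

Osgood, Phillips and Sarnak \cite{OPS} prove that isospectral sets of
smooth metrics on a closed surface are compact modulo diffeomorphisms.
Whether they are finite, see Sarnak \cite{Sa}, is not decided here. They
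need not be finite if the conformal factor is merely bounded.

\begin{thm}\label{thmC}
Let $g_0$ be a flat metric on $T$, and let $c>0$. There are uncountably
many measurable functions $\rho:T\to\{1,1+c\}$ such that the metrics
$\rho\,g_0$ have the same Floquet spectrum, and such that no bi-Lipschitz
homeomorphism of $T$ transforms one of these metrics into another.
\end{thm}

Both Theorem~\ref{thmB} and Theorem~\ref{thmC} are consequences of
Theorem~\ref{thm-main} in \S\ref{sect-fam}.\medskip

The algebraic tool is classical. The trace of a word in two elements of
$\SL_2(\CC)$ does not change if the word is read backwards. Horowitz
\cite{Ho} showed that arbitrarily many non-conjugate words can have the
same trace, and Randol \cite{Ra} deduced that the length spectrum of a
hyperbolic surface has unbounded multiplicity. I apply such identities to
transfer matrices, in all Fourier modes and at all values of the spectral
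parameter simultaneously.

In \S\ref{sect-tw} we reduce the twisted spectra to traces of monodromy
matrices. Section~\ref{sect-te} constructs conformal factors for which all
these traces agree. In \S\ref{sect-iso} we show that the resulting metrics
are different, and arrive at Theorem~\ref{thm-main}.
Subsection~\ref{sect-ext} gives tori without any symmetry, Klein bottles,
products with a circle, and potentials on the circle that are isospectral
for every value of Planck's constant. Section~\ref{sect-ex} treats the
example with three ridges by a direct computation.

\section{Twisted spectra}\label{sect-tw}
Here we fix the class of metrics, and determine which data control their
spectra.

\subsection{Metrics and characters}
A lattice in the plane can be rotated such that one of its primitive
vectors is vertical. So up to a scale factor each flat torus has the form
$\RR^2/\Lambda$ with
\begin{equation}\label{lattice}
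\Lambda=\ZZ\,(1,\tau)+\ZZ\,(0,p),\qquad \tau\in\RR,\quad p>0 .
\end{equation}

\begin{defn}
A \emph{profile} is a bounded measurable function $f\geq0$ on $\RR$ with
period $1$. We identify profiles that agree almost everywhere. The
associated metric on $\RR^2$ and on $\RR^2/\Lambda$ is
\begin{equation}\label{metric}
g_f=\rho(x)\,(dx^2+dy^2),\qquad \rho=1+f .
\end{equation}
\end{defn}

For a homomorphism $\chi:\Lambda\to\CC^\ast$ and $\ld\in\CC$ we denote by
$E_f(\chi,\ld)$ the space of $u\in H^2_{\mathrm{loc}}(\RR^2)$ that satisfy
\begin{equation}\label{eig}
-(\partial_x^2+\partial_y^2)\,u=\ld\,\rho\,u,\qquad
u(\,\cdot+\omega)=\chi(\omega)\,u\quad\text{for }\omega\in\Lambda .
\end{equation}
If $\chi$ is unitary these are the eigenspaces of the twisted Laplace
operator of $g_f$. That is the self-adjoint operator with compact
resolvent associated to the form $\int|\nabla u|^2\,dx\,dy$ and the
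measure $\rho\,dx\,dy$. The \emph{Bloch variety} of $g_f$ is the set of
all $(\chi,\ld)$, with $\chi$ not necessarily unitary, for which
$E_f(\chi,\ld)\neq\{0\}$.

\subsection{Monodromy}
Let $I=[-\frac12,\frac12]$, and let
$X:[0,\infty)\to\mathfrak{sl}_2(\CC)$ be continuous. For a bounded
measurable function $f\geq0$ on $I$ we solve
\begin{equation}\label{fund}
\Phi'(x)=X\bigl(f(x)\bigr)\,\Phi(x),\qquad \Phi(-\tfrac12)=1,
\end{equation}
with $\Phi$ absolutely continuous. We put
$M_X(f)=\Phi(\frac12)\in\SL_2(\CC)$.

\begin{defn}
Two profiles $f$ and $\tilde f$ are \emph{trace equivalent} if
$\tr M_X(f)=\tr M_X(\tilde f)$ for all continuous
$X:[0,\infty)\to\mathfrak{sl}_2(\CC)$.
\end{defn}

Our eigenvalue problems lead to systems of the form
\begin{equation}\label{syst}
Y'(x)=J\,\Bigl(P\bigl(f(x)\bigr)+\ld\,Q\bigl(f(x)\bigr)\Bigr)\,Y(x),
\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\end{equation}
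where $P$ and $Q$ are continuous functions on $[0,\infty)$ with values in
the real symmetric $2\times2$-matrices. We call $(P,Q)$
\emph{admissible} in each of the following two cases:
\begin{enumerate}
\item[(a)] $Q(t)$ is positive definite for all $t$;
\item[(b)] $Q(t)=\diag\bigl(q(t),0\bigr)$ with $q(t)>0$, and
$P_{22}(t)>0$, for all $t$.
\end{enumerate}
For real $\ld$ each non-zero real solution of \eqref{syst} then satisfies
\begin{equation}\label{pos}
\int_I Y^{\mathsf T}\,Q(f)\,Y\,dx>0 .
\end{equation}
In case (b) this holds since $Y_1'=P_{21}Y_1+P_{22}Y_2$, so that $Y_1$
cannot vanish identically on $I$.

A trace does not distinguish the identity matrix from other unipotent
matrices. To get multiplicities we use the dependence on $\ld$, as one
does for Hill's equation; compare Chapter~2 of \cite{MW}.

\begin{lem}\label{lem-mult}
Let $(P,Q)$ be admissible, $\ld_0\in\RR$, and $z\in\CC$ with $|z|=1$. The
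dimension of the space of solutions $Y:\RR\to\CC^2$ of \eqref{syst} with
$\ld=\ld_0$ and $Y(x+1)=z\,Y(x)$ depends only on the trace equivalence
class of the profile $f$.
\end{lem}
\begin{proof}
Write $M(\ld)=M_X(f)$ with $X=J(P+\ld Q)$. The entire function
$\delta(\ld)=\tr M(\ld)$ depends only on the class of $f$. The dimension
in question is that of $\ker\bigl(M(\ld_0)-z\bigr)$. It is $0$ if
$\delta(\ld_0)\neq z+z^{-1}$. It is $1$ if $\delta(\ld_0)=z+z^{-1}$ and
$z\neq\pm1$.

There remains the case $z=\pm1$ and $\delta(\ld_0)=2z$. Then
$M(\ld_0)=z(1+R)$ with a real nilpotent matrix $R$. We can write
$R=\kappa\,vv^{\mathsf T}J$ with $v\in\RR^2\smallsetminus\{0\}$ and
$\kappa\in\RR$. The dimension is $2$ if $\kappa=0$, and $1$ otherwise.

The fundamental matrix $\Phi$ at $\ld_0$ has determinant $1$, hence
$\Phi^{-1}J=J\Phi^{\mathsf T}$. Variation of constants gives
\[
M'(\ld_0)=M(\ld_0)\int_I\Phi^{-1}J\,Q(f)\,\Phi\,dx=M(\ld_0)\,J\,G,
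\qquad G=\int_I\Phi^{\mathsf T}Q(f)\,\Phi\,dx .
\]
The matrix $G$ is symmetric, so $\tr(JG)=0$. With $J^2=-1$ we obtain
\[ \delta'(\ld_0)=-z\,\kappa\;v^{\mathsf T}G\,v . \]
By \eqref{pos} we have $v^{\mathsf T}Gv>0$. So the dimension is $2$ if and
only if $\delta'(\ld_0)=0$.
\end{proof}

\subsection{Separation of variables}
The equation
\begin{equation}\label{sl}
-u''+\mu\,u=\ld\,(1+f)\,u
\end{equation}
is equivalent to \eqref{syst} for $Y=(u,u')^{\mathsf T}$, with
$P(t)=\diag(-\mu,1)$ and $Q(t)=\diag(1+t,0)$. This pair is admissible for
all real $\mu$.

\begin{prop}\label{prop-isosp}
Let $f$ and $\tilde f$ be trace equivalent profiles, and let $\Lambda$ be
as in \eqref{lattice}. Then $g_f$ and $g_{\tilde f}$ have the same Bloch
variety, and
\[ \dim E_f(\chi,\ld)=\dim E_{\tilde f}(\chi,\ld) \]
for all unitary $\chi$ and all $\ld$. If the profiles are smooth, then the
twisted Laplace operators on forms and the twisted Dirac operators are
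isospectral as well, for each unitary $\chi$.
\end{prop}
\begin{proof}
Let $\eta$ run through the complex numbers with
$e^{i\eta p}=\chi(0,p)$. Each $u\in E_f(\chi,\ld)$ has a Fourier expansion
$u(x,y)=\sum_\eta u_\eta(x)\,e^{i\eta y}$. The coefficient $u_\eta$
satisfies \eqref{sl} with $\mu=\eta^2$, and
\begin{equation}\label{quasi}
u_\eta(x+1)=z_\eta\,u_\eta(x),\qquad z_\eta=\chi(1,\tau)\,e^{-i\eta\tau}.
\end{equation}
Conversely, each such solution gives an element
$u_\eta(x)\,e^{i\eta y}$ of $E_f(\chi,\ld)$.

So $(\chi,\ld)$ is in the Bloch variety if and only if for some $\eta$ the
monodromy matrix of \eqref{sl} has trace $z_\eta+z_\eta^{-1}$. This
condition is the same for $f$ and $\tilde f$. If $\chi$ is unitary, then
$\eta$ is real, $|z_\eta|=1$, and only real $\ld$ have to be considered.
The dimension of $E_f(\chi,\ld)$ is the sum over $\eta$ of dimensions to
which Lemma~\ref{lem-mult} applies.

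Now let the profiles be smooth. The Hodge star identifies the eigenspaces
on $2$-forms with those on functions. For $\ld\neq0$ the eigenspace on
$1$-forms is $dE_f(\chi,\ld)\oplus{\ast}\,dE_f(\chi,\ld)$. For $\ld=0$ it
is isomorphic to a twisted cohomology group, which does not depend on the
metric.

The Dirac operator of the Euclidean plane is
$D_0=-J\partial_x-i\sigma\partial_y$, with
$\sigma=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$. By
conformal covariance, see \cite{Hi}, the Dirac operator of $g_f$ is
$\rho^{-3/4}D_0\,\rho^{1/4}$. A change of the spin structure amounts to
multiplication of $\chi$ by a character of order $2$. So we have to count
the solutions of $D_0\psi=\ld\,\rho^{1/2}\psi$ that transform according
to $\chi$. For a Fourier term $\psi=Y(x)\,e^{i\eta y}$ this is
\eqref{syst} with $P(t)=-\eta\sigma$ and $Q(t)=(1+t)^{1/2}\cdot1$, together
with the condition $Y(x+1)=z_\eta Y(x)$. We apply Lemma~\ref{lem-mult}
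again.
\end{proof}

\section{Trace equivalent profiles}\label{sect-te}
Translation of a profile preserves its trace equivalence class. To find
less obvious equivalences we build profiles out of two kinds of pieces.
The monodromy matrix is then a word in two matrices.

\subsection{Words in two matrices}
A \emph{word} $w$ is a finite sequence of letters $a$ and $b$. By $w^\ast$
we denote the word read backwards, and by $w(A,B)$ the product obtained by
substituting matrices for the letters. For pairs in $\SL_2(\CC)$ we write
$(A,B)\sim(\tilde A,\tilde B)$ if
\[
\tr A=\tr\tilde A,\qquad \tr B=\tr\tilde B,\qquad
\tr AB=\tr\tilde A\tilde B .
\]
The next lemma rests on the trace identities of Vogt and Fricke; see
\cite{Ho}. We include the proof.

\begin{lem}\label{lem-word}
If $(A,B)\sim(\tilde A,\tilde B)$, then we have for all words $v$ and $w$
\[
\bigl(v(A,B),w(A,B)\bigr)\;\sim\;
\bigl(v(\tilde A,\tilde B),w(\tilde A,\tilde B)\bigr)\;\sim\;
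\bigl(v^\ast(\tilde A,\tilde B),w^\ast(\tilde A,\tilde B)\bigr).
\]
\end{lem}
\begin{proof}
Put $\alpha=\tr A$, $\beta=\tr B$ and $\gamma=\tr AB$. The
Cayley--Hamilton identity and its polarization give
\[
A^2=\alpha A-1,\qquad B^2=\beta B-1,\qquad
BA=-AB+\beta A+\alpha B+\gamma-\alpha\beta .
\]
By induction on the length, each word in $A$ and $B$ is a linear
combination of $1$, $A$, $B$ and $AB$, with coefficients that are
polynomials in $\alpha,\beta,\gamma$ depending only on the word. So its
trace is such a polynomial as well. We apply this to $v$, $w$ and $vw$ to
get the first relation.

Each pair is equivalent to the pair of its transposes. So in the first
relation we may replace $(\tilde A,\tilde B)$ by
$(\tilde A^{\mathsf T},\tilde B^{\mathsf T})$. We have
$v(\tilde A^{\mathsf T},\tilde B^{\mathsf T})
=v^\ast(\tilde A,\tilde B)^{\mathsf T}$, and similarly for $w$.
Transposing once more we obtain the second relation.
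\end{proof}

\subsection{Reflection of digits}\label{sect-dig}
Let $K$ be an odd positive integer. A \emph{digit set} for the base $K$ is
a subset $D$ of $\{d\in\ZZ: |d|<K/2\}$. Then $-D$ is a digit set too. For a
function $\ph$ on $I$, extended by zero outside $I$, we put
\begin{equation}\label{Sdef}
(S_{K,D}\,\ph)(x)=\sum_{d\in D}\ph(Kx-d)\qquad(x\in I).
\end{equation}
So we divide $I$ into $K$ equal intervals, with midpoints $d/K$, and place
a compressed copy of $\ph$ on those with $d\in D$.

We fix bases $K_1,\dots,K_n$ with digit sets $D_1,\dots,D_n$, and a bounded
measurable function $\ph\geq0$ on $I$. For $\e\in\{1,-1\}^n$ let $f_\e$ be
the profile that is given on $I$ by
\begin{equation}\label{fdef}
f_\e=S_{K_1,\e_1D_1}\,S_{K_2,\e_2D_2}\cdots S_{K_n,\e_nD_n}\,\ph .
\end{equation}
With $\ell_j=(K_1\cdots K_j)^{-1}$, it consists of copies of $\ph$ of width
$\ell_n$, centered at the points
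\begin{equation}\label{centers}
\sum_{j=1}^n\e_j\,d_j\,\ell_j\bmod 1,\qquad d_j\in D_j .
\end{equation}

\begin{prop}\label{prop-te}
The $2^n$ profiles $f_\e$ are trace equivalent.
\end{prop}
\begin{proof}
We prove by induction on $n$ the stronger statement that
\begin{equation}\label{indhyp}
\bigl(M_X(f_\e),M_X(0)\bigr)\sim\bigl(M_X(f_{\e'}),M_X(0)\bigr)
\end{equation}
for all $\e$, $\e'$ and $X$. For $n=0$ there is nothing to prove.

To a base $K$ and a digit set $D$ we associate a word $v_D$ of length $K$.
We let $d$ run down from $(K-1)/2$ to $-(K-1)/2$, and write $a$ if $d\in D$
and $b$ otherwise. Then $v_{-D}=v_D^\ast$. Consider \eqref{fund} for a
function $S_{K,D}\,h$. The substitution $x\mapsto Kx-d$ shows that the
transfer matrix across the interval with midpoint $d/K$ is $M_{X/K}(h)$
if $d\in D$, and $M_{X/K}(0)$ otherwise. Hence
\begin{equation}\label{renorm}
M_X(S_{K,D}\,h)=v_D\bigl(M_{X/K}(h),M_{X/K}(0)\bigr),\qquad
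M_X(0)=M_{X/K}(0)^K .
\end{equation}

Now write $f_\e=S_{K_1,\e_1D_1}h$ and $f_{\e'}=S_{K_1,\e_1'D_1}\tilde h$.
The induction hypothesis, applied to $X/K_1$, gives
\[
\bigl(M_{X/K_1}(h),M_{X/K_1}(0)\bigr)\sim
\bigl(M_{X/K_1}(\tilde h),M_{X/K_1}(0)\bigr).
\]
We use Lemma~\ref{lem-word} with $v=v_{\e_1D_1}$ and $w=b^{K_1}=w^\ast$. By
\eqref{renorm} the first relation in that lemma gives \eqref{indhyp} if
$\e_1'=\e_1$, and the second one gives it if $\e_1'=-\e_1$.
\end{proof}

\subsection{Smooth profiles}\label{sect-smooth}
By a \emph{ridge} we mean a function $\ph\in C^\infty(\RR)$ that is
positive on $(-\frac14,\frac14)$, is zero elsewhere, and is not even. For
instance,
\begin{equation}\label{ridge}
\ph(t)=(1+t)\,\exp\Bigl(\frac{-1}{1-16t^2}\Bigr)\qquad(|t|<\tfrac14).
\end{equation}
We take $K_j=7$ and $D_j=\{0,1,3\}$ for all $j$. Then \eqref{fdef} gives
the smooth profiles
\begin{equation}\label{fsmooth}
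f_\e(x)=\sum_{s\in C_\e}\ph(7^nx-s),\qquad
C_\e=\Bigl\{\sum_{j=1}^n\e_j\,d_j\,7^{n-j}: d_j\in\{0,1,3\}\Bigr\}+7^n\ZZ .
\end{equation}
For $n=0$ we have $C_\e=\ZZ$.

\subsection{Profiles with two values}\label{sect-cantor}
Infinitely many digits can be used if we give up continuity. We take
\begin{equation}\label{cantordata}
K_j=3^{j+1},\qquad D_j=\{d\in\ZZ:|d|<K_j/2\}\smallsetminus\{0,1,3\}
\qquad(j\geq1),
\end{equation}
and $\ph=c$ on $I$, with $c>0$. Let $\e=(\e_j)_{j\geq1}$ be an infinite
sequence of signs. The profile in \eqref{fdef} for $(\e_1,\dots,\e_n)$ is
$c$ times the characteristic function of a closed periodic set
$Z_\e^{(n)}$. This set is the union of the closed intervals of length
$\ell_n$ centered at the points \eqref{centers}. We call these the
\emph{intervals of level $n$}. Here $\ell_0=1$, and the intervals of level
$0$ are the integral translates of $I$. The sets $Z^{(n)}_\e$ decrease with
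$n$. We put
\begin{equation}\label{fcantor}
Z_\e=\bigcap_n Z^{(n)}_\e,\qquad f^\infty_\e=c\,\mathbf 1_{Z_\e}.
\end{equation}
The measure of $Z_\e\cap I$ is $\prod_{j\geq1}(1-3^{-j})\in(0,1)$.

\begin{prop}\label{prop-te-inf}
All profiles $f_\e^\infty$ are trace equivalent.
\end{prop}
\begin{proof}
Put $f^{(n)}_\e=c\,\mathbf 1_{Z^{(n)}_\e}$. The functions
$X\circ f^{(n)}_\e$ are uniformly bounded, and converge in $L^1(I)$ to
$X\circ f^\infty_\e$. By Gronwall's inequality $M_X(f^{(n)}_\e)$ converges
to $M_X(f^\infty_\e)$. For each $n$ the trace of $M_X(f_\e^{(n)})$ is
independent of $\e$, by Proposition~\ref{prop-te}.
\end{proof}

\section{Isospectral families of metrics}\label{sect-iso}
At this point we have many metrics with the same spectra. We still have to
tell them apart. We do this first for the profiles, and then for the
metrics.

\subsection{Congruence of profiles}
We call two profiles \emph{congruent} if $\tilde f(x)=f(\theta x+t)$ for
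some $\theta\in\{1,-1\}$ and $t\in\RR$.

\begin{lem}\label{lem-cong}
Let $n\geq0$, and let the $f_\e$ be as in \eqref{fsmooth}, for a ridge
$\ph$. If $f_{\e'}(x)=f_\e(\theta x+t)$ with $\theta\in\{1,-1\}$, then
$\theta=1$, $t\in\ZZ$ and $\e'=\e$.
\end{lem}
\begin{proof}
The components of the set $\{f_\e>0\}$ are intervals with midpoints
$7^{-n}s$, $s\in C_\e$. So $\theta C_{\e'}+m=C_\e$, with $m=7^nt\in\ZZ$.
Comparison of the two functions on one component gives
$\ph(r)=\ph(\theta r)$ for all $r$. Hence $\theta=1$.

We show by induction on $n$ that $C_{\e'}+m=C_\e$ implies $\e'=\e$ and
$m\in7^n\ZZ$. This is clear for $n=0$. For $n\geq1$ reduction modulo $7$
gives
\[ \e_n'\{0,1,3\}+m=\e_n\{0,1,3\}\qquad\text{in }\ZZ/7\ZZ . \]
In cyclic order the successive differences of $\{0,1,3\}$ are $1,2,4$, and
those of $-\{0,1,3\}$ are $4,2,1$. These sequences are not cyclic
permutations of each other, and neither is fixed by a non-trivial cyclic
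permutation. So $\e_n'=\e_n$ and $m\in7\ZZ$. The multiples of $7$ in $C_\e$
form the set $7\,C_{(\e_1,\dots,\e_{n-1})}$, and similarly for $\e'$. We
apply the induction hypothesis with $m/7$.
\end{proof}

\begin{lem}\label{lem-cong-inf}
If $f^\infty_\e$ and $f^\infty_{\e'}$ are congruent, then $\e'=\e$ or
$\e'=-\e$.
\end{lem}
\begin{proof}
The set $Z_\e$ meets each of its intervals of level $n$ in a set of
positive measure. So $Z_\e$ is the essential support of $f_\e^\infty$. Since
$-Z_\e=Z_{-\e}$, it suffices to recover $\e$ from an arbitrary translate of
$Z_\e$.

The extreme digits $\pm(K_j-1)/2$ have absolute value at least $4$, and
belong to $\e_jD_j$. Hence the end points of all intervals of all levels
are in $Z_\e$. So the components of $\RR\smallsetminus Z_\e$ are the
following. For each $j\geq1$ and each interval of level $j-1$, with
midpoint $m\in\ell_{j-1}\ZZ$, there is a component of length $2\ell_j$ with
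midpoint $m+\frac12\e_j\ell_j$, and a component of length $\ell_j$ with
midpoint $m+3\e_j\ell_j$.

The numbers $\ell_j$ and $2\ell_j$ with $j\geq1$ are all different. Subtract
the midpoint of any component of length $2\ell_j$ from the midpoint of any
component of length $\ell_j$. The result is congruent to
$\frac52\e_j\ell_j$ modulo $K_j\ell_j$, and is not changed by a translation
of $Z_\e$. Since $K_j>5$, it determines $\e_j$.
\end{proof}

\subsection{Isometries}
\begin{lem}\label{lem-isom}
Let $f$ and $\tilde f$ be non-constant profiles with essential infimum $0$.
Suppose that $F$ is a bi-Lipschitz homeomorphism of $\RR^2$ with
$F^\ast g_f=g_{\tilde f}$ almost everywhere. Then $f$ and $\tilde f$ are
congruent.
\end{lem}
For smooth profiles this applies to each isometry
$(\RR^2,g_{\tilde f})\to(\RR^2,g_f)$.
\begin{proof}
The differential of $F$ is a similarity almost everywhere. So $F$ or its
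complex conjugate is a $1$-quasiconformal, and hence conformal,
automorphism of $\CC$; see \cite{LV}. (For a diffeomorphism this is
immediate.) Thus $F$ is a Euclidean similarity, with some ratio $r>0$. Its
first coordinate has the form $\theta x+\theta'y+t$, with
$\theta^2+\theta'^2=r^2$, and
\[
r^2\,\bigl(1+f(\theta x+\theta'y+t)\bigr)=1+\tilde f(x)
\qquad\text{almost everywhere.}
\]
Comparison of the essential infima gives $r=1$. If $\theta'\neq0$ we could
fix a suitable $x$ and conclude that $f$ is constant. So $\theta'=0$ and
$\theta=\pm1$.
\end{proof}

\subsection{The families}\label{sect-fam}
\begin{thm}\label{thm-main}
Let $\Lambda$ be a lattice as in \eqref{lattice}. Let $\mathcal F$ be one
of the following families of profiles:
\begin{enumerate}
\item[(a)] the $2^n$ smooth profiles $f_\e$ in \eqref{fsmooth}, for a given
ridge $\ph$ and a given $n\geq1$;
\item[(b)] the profiles $f^\infty_\e$ in \eqref{fcantor} with $\e_1=1$, for
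a given $c>0$.
\end{enumerate}
Then the metrics $g_f$ on $\RR^2/\Lambda$ with $f\in\mathcal F$ have the
same Bloch variety, and for each unitary character of $\Lambda$ their
twisted Laplace operators are isospectral. In case {\upshape(a)} this holds
also for the Laplace operators on forms and for the Dirac operators.

The lifts to $\RR^2$ of two of these metrics, for different $\e$, are not
transformed into each other by any bi-Lipschitz homeomorphism. In
particular, in case {\upshape(a)} they are not isometric.
\end{thm}
\begin{proof}
The profiles in $\mathcal F$ are trace equivalent by
Proposition~\ref{prop-te} or Proposition~\ref{prop-te-inf}. So
Proposition~\ref{prop-isosp} gives the statements on the spectra. The
profiles are non-constant and have essential infimum $0$. They are
pairwise non-congruent by Lemma~\ref{lem-cong} or
Lemma~\ref{lem-cong-inf}. Lemma~\ref{lem-isom} gives the remaining
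statements.
\end{proof}

To obtain Theorem~\ref{thmB} we scale $g_0$ such that the lattice has the
form \eqref{lattice}, and take $n$ with $2^n\geq N$. A positive multiple of
a ridge is a ridge, and $f_\e$ depends linearly on $\ph$. So for a
sufficiently small multiple all functions $1+f_\e$ are in $\mathcal U$.
Theorem~\ref{thmC} follows from case (b), since a bi-Lipschitz
homeomorphism of the torus lifts to one of the plane.

\subsection{Extension}\label{sect-ext}
Trace equivalence concerns all systems of rank two at once. So the same
profiles can be used in other situations. In this subsection $\ph$ is a
ridge, $n\geq1$, and $f_\e$ is as in \eqref{fsmooth}.

The metrics $g_f$ are invariant under a circle action. That is not
essential.

\begin{prop}\label{prop-liou}
Let $h(y)=2\sum_{m\in\ZZ}\ph(y-m)$. The $2^n$ metrics
\[ \bigl(1+f_\e(x)+h(y)\bigr)\,(dx^2+dy^2) \]
on $\RR^2/\ZZ^2$ have the same Floquet spectrum. They are pairwise
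non-isometric, and their isometry groups are trivial.
\end{prop}
\begin{proof}
Fix a unitary $\chi$ and a real $\ld$. The operator
$-\partial_y^2-\ld h$ with the condition $v(y+1)=\chi(0,1)\,v(y)$ has an
orthonormal basis of eigenfunctions $v_j$, with real eigenvalues $\mu_j$.
These do not depend on $\e$. The eigenspace for $(\chi,\ld)$ is the direct
sum over $j$ of the spaces of functions $u(x)\,v_j(y)$, where $u$ satisfies
\eqref{sl} with $\mu=\mu_j$ and $u(x+1)=\chi(1,0)\,u(x)$. By
Lemma~\ref{lem-mult}, applied with $\mu$ fixed, the dimensions do not
depend on $\e$.

Write $\rho_\e=1+f_\e(x)+h(y)$. An isometry from the metric for $\e'$ to
that for $\e$ lifts to a similarity $F$ of the plane. Both conformal
factors have minimum $1$. So $F$ is a Euclidean motion, and
$\rho_\e\circ F=\rho_{\e'}$. The components of $\{\rho_\e=1\}$ are
non-degenerate rectangles with sides parallel to the axes. Hence $F$
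preserves or interchanges the two coordinate directions. The oscillation
of $\rho_\e$ is $\max\ph$ on each horizontal line, and $2\max\ph$ on each
vertical line. So the directions are preserved, and
$F(x,y)=(\theta x+t,\theta'y+t')$ with $\theta,\theta'\in\{1,-1\}$. Taking
the minimum over $y$, respectively over $x$, we find
\[ f_{\e'}(x)=f_\e(\theta x+t),\qquad h(y)=h(\theta'y+t'). \]
We apply Lemma~\ref{lem-cong} to both relations, for the second one with
$n=0$ and the ridge $2\ph$. This shows that $\e'=\e$, and that $F$ is a
translation by an element of $\ZZ^2$.
\end{proof}

\begin{prop}\label{prop-other}
\begin{enumerate}
\item[(i)] Consider the Klein bottle obtained from $\RR^2$ by the
identifications $(x,y)\sim(x,y+p)\sim(x+1,-y)$. On it the $2^n$ metrics
$g_{f_\e}$ are isospectral and pairwise non-isometric.
\item[(ii)] Let $(W,g_W)$ be a closed connected Riemannian manifold of
dimension $d\geq1$ with constant scalar curvature. The $2^n$ metrics
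$(1+f_\e(x))\,(dx^2+g_W)$ on $(\RR/\ZZ)\times W$ are isospectral and
pairwise non-isometric.
\item[(iii)] For every $\hbar>0$ the $2^n$ operators
$-\hbar^2\partial_x^2+f_\e$ on $\RR/\ZZ$ are isospectral. The potentials
$f_\e$ are pairwise non-congruent.
\end{enumerate}
\end{prop}
\begin{proof}
On the Klein bottle the eigenspaces are spanned by functions
$u(x)\cos\eta y$ with $u(x+1)=u(x)$ and functions $u(x)\sin\eta y$ with
$u(x+1)=-u(x)$. Here $\eta\in\frac{2\pi}p\ZZ_{\geq0}$, and $u$ satisfies
\eqref{sl} with $\mu=\eta^2$. So (i) follows from
Proposition~\ref{prop-te} and Lemmas \ref{lem-mult}, \ref{lem-cong}
and~\ref{lem-isom}.

For (ii) we expand in eigenfunctions of $W$. Put $\rho=1+f_\e$ and
$k=(d-1)/2$. An eigenvalue $\mu$ of $W$ leads to the periodic problem
\[ -(\rho^ku')'+\mu\,\rho^k\,u=\ld\,\rho^{k+1}u . \]
For $Y=(u,\rho^ku')^{\mathsf T}$ this is \eqref{syst}, with the admissible
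pair
\[
P(t)=\diag\bigl(-\mu(1+t)^k,(1+t)^{-k}\bigr),\qquad
Q(t)=\diag\bigl((1+t)^{k+1},0\bigr).
\]
So the metrics are isospectral.

With $r=\rho^{1/2}$ and $ds=r\,dx$ the metric is $ds^2+r(s)^2g_W$. If $R_W$
is the scalar curvature of $W$, its scalar curvature is
\[ R=\frac{R_W}{r^2}-2d\,\frac{r_{ss}}r-d(d-1)\,\frac{r_s^2}{r^2}. \]
Since $r=1$ on an interval, $R$ could be constant only if $R=R_W$.
Uniqueness for this differential equation would then give $r=1$
everywhere, which is false. Hence $R$ attains a regular value. The
components of the corresponding level set are fibers $\{s\}\times W$. So an
isometry between two of the metrics sends some fiber to a fiber. It
preserves the geodesics normal to that fiber. Therefore it sends all
fibers to fibers, by a map of the form $s\mapsto\pm s+s_0$. A fiber has
volume $r(s)^d\,\mathrm{vol}(W)$, so the two functions $r$ correspond under
this map. Since $dx=ds/r$, the profiles are congruent.
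Lemma~\ref{lem-cong} completes the proof of (ii).

For (iii) we use Lemma~\ref{lem-mult} with $P(t)=\diag(-t/\hbar^2,1)$ and
$Q(t)=\diag(1/\hbar^2,0)$, and Lemma~\ref{lem-cong}.
\end{proof}

\subsection{Remarks}
\subsubsection{Comparison with transplantation}
In Sunada's method an eigenfunction is cut into pieces, which are
recombined with constant coefficients. That works for all natural
operators at once. Here we compare the metrics separately in each Fourier
mode and for each eigenvalue, and we use that the resulting systems have
rank two. I make no claim for operators that lead to systems of higher
rank.

\subsubsection{Comparison with other rearrangements}
Moving or reflecting a bump is a known way to preserve the lengths of
periodic orbits, or semiclassical expansions. Fulling and Kuchment
\cite{FK}, for billiards, and Guillemin and Hezari \cite{GH}, for
potentials on the line, give pairs of this kind for which the exact
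spectra are different. For a single $\hbar$ there are many isospectral
periodic potentials; see McKean and Trubowitz \cite{MT}. The point of
Proposition~\ref{prop-other}(iii) is that the same potentials work for all
$\hbar$.

Reflection of one summand in a sum of finite sets, as in \eqref{centers},
is the standard construction of sets with the same differences. See
Rosenblatt and Seymour \cite{RS}. Proposition~\ref{prop-te} shows that for
summands on separated scales it also preserves the traces of the monodromy
matrices.

\subsubsection{Limits of the method}
The smooth profiles are not real-analytic. Their number of ridges grows
with the size of the family, so we do not get an infinite family of smooth
metrics. Moreover, we use that the monodromy is taken around a circle. For
a sphere of revolution the spectrum is given by a matrix coefficient
instead of a trace, and Lemma~\ref{lem-word} does not apply. The case of
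genus $0$ is not settled here. See Zelditch \cite{Ze} for a uniqueness
theorem in a class of analytic spheres of revolution.

\section{Tori with three ridges}\label{sect-ex}
We conclude with the case $n=1$, where the equality of the traces can be
read off from a formula. With $\ph$ as in \eqref{ridge} the two metrics on
$\RR^2/\ZZ^2$ are $\rho_\pm(x)\,(dx^2+dy^2)$, with
\begin{equation}\label{three}
\rho_\pm(x)=1+\ph(7x)+\ph(7x\mp1)+\ph(7x\mp3)\qquad(|x|\leq\tfrac12).
\end{equation}

More generally, take three congruent and equally oriented pieces, separated
by intervals of lengths $t_1,t_2,t_3\geq0$ on which $f=0$. In the Fourier
mode $\eta$ we put $k^2=\ld-\eta^2$, and assume $k\neq0$. In the basis
$(1,ik)^{\mathsf T}$, $(1,-ik)^{\mathsf T}$ for the Cauchy data, the transfer
matrices of \eqref{sl} across a piece and across a flat interval of length
$t$ have the form
\[
A=\begin{pmatrix}\alpha&\beta\\ \beta'&\alpha'\end{pmatrix},\qquad
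B_t=\begin{pmatrix}e^{ikt}&0\\0&e^{-ikt}\end{pmatrix}.
\]
The entries of $A$ depend on $\ld$, on $\eta$ and on the shape of the
piece. With $L=t_1+t_2+t_3$ we find
\begin{equation}\label{tr3}
\begin{aligned}
\tr\bigl(AB_{t_1}AB_{t_2}AB_{t_3}\bigr)
&=\alpha^3e^{ikL}+\alpha'^3e^{-ikL}\\
&\quad+\beta\beta'\sum_{j=1}^3
\Bigl(\alpha\,e^{ik(L-2t_j)}+\alpha'\,e^{-ik(L-2t_j)}\Bigr).
\end{aligned}
\end{equation}
This is symmetric in $t_1,t_2,t_3$. By continuity the symmetry of the trace
holds for $k=0$ as well.

In \eqref{three} the pieces have length $\frac17$. In cyclic order the
intervals between them have lengths $0,\frac17,\frac37$ for $\rho_+$, and
$\frac37,\frac17,0$ for $\rho_-$. By \eqref{tr3} and the proof of
Lemma~\ref{lem-mult} the spectrum does not detect this order. An isometry
between the two tori would have to reverse the $x$-direction to match the
spacings, and to preserve it to match the shape of the ridges. So the
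metrics in \eqref{three} are a pair as in Theorem~\ref{thmA}.

\raggedright
\end{document}
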